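\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{problem}[subsection]{Problem}

\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Xbold}{\mathbf{X}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Optimal Towers of Curves of $p$-Rank Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be an even power of a prime $p$. We construct an explicit
tower of curves over $\bF_q$ which attains the Drinfeld--Vl\u{a}du\c{t}
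bound and in which every curve has $p$-rank zero. It follows that the
$p$-torsion limit of Cascudo, Cramer and Xing vanishes at Ihara's
constant. For odd powers $q>p$, the same equations give towers of
$p$-rank zero meeting the bound of Bassa, Beelen, Garcia and
Stichtenoth. A variant gives asymptotically good towers of $p$-rank zero
over the prime fields. The curves are components of Lang torsors on the
affine line, and their genus is bounded by estimating the radius of
convergence of Taylor series at infinity.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $\bF_q$ be a finite field of characteristic~$p$. For a smooth
projective geometrically connected curve $X$ over $\bF_q$, write $g(X)$
for its genus and $N(X)$ for the number of its $\bF_q$-points. Write
$\gamma(X)$ for its $p$-rank, so that the Jacobian of $X$ has
$p^{\gamma(X)}$ geometric points killed by $p$. A {\sl tower\/}
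$\Xbold=(X_m)$ is a sequence of such curves, joined by finite separable
morphisms $X_{m+1}\to X_m$, with $g(X_m)\to\infty$. We attach to it the
numbers
$$ \lambda(\Xbold):=\lim_{m\to\infty}\frac{N(X_m)}{g(X_m)}
   \qquad\text{and}\qquad
   \varphi(\Xbold):=\liminf_{m\to\infty}\frac{\gamma(X_m)}{g(X_m)}.
$$
The first limit exists because $N(X_m)/(g(X_m)-1)$ is eventually
non-increasing, by the Hurwitz formula.

Ihara's constant $A(q)$ is the upper limit of $N(X)/g(X)$ as
$g(X)\to\infty$. Drinfeld and Vl\u{a}du\c{t} \cite{DV} proved that
$A(q)\le\sqrt q-1$, and equality holds when $q$ is a square
(see \cite{Ihara}, \cite{TVZ}). A tower is {\sl good\/} if
$\lambda(\Xbold)>0$, and {\sl optimal\/} if $\lambda(\Xbold)=A(q)$.

Several applications of good towers, to secret sharing, to frameproof
codes and to multiplication in finite fields, also require the class
groups to have little torsion. To measure this, I.~Cascudo, R.~Cramer and
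C.~Xing \cite{CCX} introduced the {\sl torsion limit\/} $J_r(q,a)$. It is
the infimum of
$$ \liminf_{m\to\infty}\ \frac{\log_q\#\Pic^0(X_m)[r]}{g(X_m)}
$$
over all sequences of curves over $\bF_q$ with $g(X_m)\to\infty$ and
$\lim N(X_m)/g(X_m)\ge a$. For $r=p$ this torsion is controlled by the
$p$-rank. One is thus led to the following problem, which we solve in
this paper.

\begin{problem}
\label{prob:main}
Let $\bF_q$ be a finite field.
\begin{itemize}
\item[(i)]
Is there a good tower $\Xbold$ over $\bF_q$ with $\varphi(\Xbold)=0$?
\item[(ii)]
If $q$ is a square, is there an optimal one?
\end{itemize}
\end{problem}

As far as I know, the best earlier result towards~(ii) is the following.

\begin{theorem}[Bassa--Beelen; Cascudo--Cramer--Xing]
\label{thm:known}
{\rm (See \cite{BB} and \cite{CCX}.)}
Let $q$ be a square. The optimal tower $\Xbold$ of Garcia and Stichtenoth
\cite{GS} satisfies $\varphi(\Xbold)=1/(\sqrt q+1)$. Consequently
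$$ J_p(q,A(q))\le\frac{\log_q p}{\sqrt q+1}.
$$
\end{theorem}

For cubic fields, the $p$-ranks of towers meeting Zink's bound
\cite{Zink} have been studied in \cite{BB} and \cite{ABN}; the values of
$\varphi$ found there are positive. For square $q$, N.~Anbar,
H.~Stichtenoth and S.~Tutdere \cite{AST} have constructed good towers
with $\varphi$ below any prescribed positive number. I know of no earlier
good tower with $\varphi=0$.

Our main result makes the $p$-rank of each individual curve vanish.

\begin{theorem}
\label{thm:main}
Let $s$ be a power of $p$ with $1<s<q$, and put
$$ \kappa:=\frac1{s-1}+\frac1{q/s-1}.
$$
For $m\ge1$, consider the smooth affine curve over $\bF_p$ with
coordinates $t,x_1,\dots,x_m$ and equations
$$ x_i^{\,q}-x_i=t\,x_{i-1}^{\,s}\qquad(1\le i\le m),
   \qquad\text{where $x_0:=1$}.
$$
Let $X_m$ be the smooth projective model of its component through the
origin, regarded as a curve over $\bF_q$. Then $\Xbold=(X_m)$ is a tower
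with the following properties.
\begin{itemize}
\item[(i)]
Each $X_m$ is a Galois cover of the $t$-line, whose group is a $p$-group.
\item[(ii)]
Each $X_m$ has $p$-rank zero.
\item[(iii)]
One has $N(X_m)>\frac2\kappa\,(g(X_m)-1)$ for all $m$, and so
$\lambda(\Xbold)\ge2/\kappa$.
\end{itemize}
In particular, if $q=s^2$ then $\lambda(\Xbold)=\sqrt q-1$, and the tower
is optimal.
\end{theorem}

This answers~(\ref{prob:main})(ii). For $q=p^{2k+1}$ with $k\ge1$ and
$s=p^k$, the number $2/\kappa$ is the lower bound for $A(q)$ of Bassa,
Beelen, Garcia and Stichtenoth \cite{BBGS}, which is Zink's bound when
$k=1$; see \cite{Beelen} for a survey. So this bound too is met with
$p$-rank zero. The remaining cases of~(\ref{prob:main})(i) are covered by
the next theorem, whose constant has not been optimized.

\begin{theorem}
\label{thm:prime}
For every prime $p$, there is a tower $\Xbold$ over $\bF_p$, all of whose
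curves have $p$-rank zero, such that
$$ \lambda(\Xbold)\ge\frac{2(p-1)}{3p+1}.
$$
\end{theorem}

The class number of a curve of $p$-rank zero is prime to $p$.
Hence~(\ref{thm:main}) gives:

\begin{corollary}
\label{cor:torsion}
If $q$ is a square and $r$ is a power of $p$, then $J_r(q,A(q))=0$.
\end{corollary}

In characteristic~$2$, this removes the $2$-torsion term from the bounds
of \cite{CCX} that are stated in terms of $J_2(q,A(q))$. Here is one
instance. Let $\mu_q^{\rm sym}(n)$ be the least $k$ for which
multiplication in $\bF_{q^n}$ can be written as
$xy=\sum_{i=1}^k f_i(x)f_i(y)\,w_i$, with $\bF_q$-linear forms $f_i$ and
elements $w_i\in\bF_{q^n}$.

\begin{corollary}
\label{cor:bilinear}
If $q\ge16$ is a power of~$4$, then
$$ \liminf_{n\to\infty}\frac{\mu_q^{\rm sym}(n)}{n}
   \le2\Bigl(1+\frac1{\sqrt q-2}\Bigr).
$$
\end{corollary}

This inequality was stated in \cite{STV}, with an argument that overlooks
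the $2$-torsion (cf.~\cite{CCX}). H.~Randriambololona \cite{Ran} proved
it for squares $q\ge49$, so the new case is $q=16$.

Our results say nothing about torsion of order prime to $p$. For
non-square $q$, where $A(q)$ is unknown, we do not claim that the towers
are optimal.

We now describe the proof. The equations in~(\ref{thm:main}) are the
coefficients of a single equation $\sigma(u)=\Phi(t)\,u$ in a group of
twisted power series, where $\sigma$ is the Frobenius map. They therefore
define a torsor on the affine line under a finite $p$-group. Since
$\Phi(0)=1$, the point $t=0$ splits completely, and since only $t=\infty$
ramifies, the $p$-rank is zero (cf.~(\ref{prop:torsor})).

The main task is to bound the wild ramification at infinity, uniformly
in $m$. For this we write the Taylor series of $u$ with respect to $t$ as
an explicit sum (cf.~(\ref{lemma:taylor})). Counting degrees shows that
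it converges on a disc of radius $|t|^{-\kappa}$
(cf.~(\ref{lemma:scalar})). Cauchy's inequality on this disc then bounds
the order of $dt$ at infinity, and hence the genus
(cf.~(\ref{thm:genus})).

Several ingredients come from earlier work. Let $\tau$ be the $p$-th
power operator, and write $q=p^n$, $s=p^k$. Our equations say that the
series $\sum x_i\tau^{-i(n-k)}$ conjugates the Drinfeld module
$\tau^n-t\tau^k$ into $\tau^n$. Such conjugations go back to Drinfeld
\cite{Drinfeld}, and J.-K.~Yu \cite{Yu} used them to construct Galois
representations. Drinfeld modules of the same shape underlie the towers
of \cite{BBGS}, which are built from isogenies. The idea of measuring
ramification by the size of a disc over which a cover splits is familiar
from Deligne \cite{Deligne} and Abbes--Saito \cite{AS}. The sums of
powers of $p$ in~(\ref{lemma:scalar}) are of the kind that occur in
Abrashkin's description of ramification groups \cite{Abrashkin}. The
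proof below does not depend on these theories.

\section{Definitions and notation}
\label{sect:notation}

\subsection{}
\label{def:ring}
Fix an integer $d\ge1$ and a power $s\ge1$ of $p$. Let $B$ be a
commutative $\bF_p$-algebra. For a matrix $b\in M_d(B)$, let $b^{(s)}$ be
the matrix obtained by raising each entry to the $s$-th power. Let $R(B)$
be the ring of formal series
$$ \sum_{i\ge0}b_i\Pi^i\qquad(b_i\in M_d(B)),
   \qquad\text{with the rule $\Pi\,b=b^{(s)}\,\Pi$}.
$$
Let $U(B)\subset R(B)^\times$ be the group of series with $b_0=1$, and
let $U_m(B)$ be its image modulo $\Pi^{m+1}$. These constructions are
functorial in $B$. In particular, the $q$-th power map of $B$ induces a
ring endomorphism
$$ \sigma:R(B)\to R(B),\qquad
   \sum b_i\Pi^i\mapsto\sum b_i^{(q)}\Pi^i .
$$
The group $U_m(\bF_q)$ has order $q^{d^2m}$.

\subsection{}
\label{def:admissible}
We call an element $\Phi=\Phi(t)\in U(\bF_p[t])$ {\sl admissible\/} if
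$\Phi(0)=1$ and $\Phi(1)$ has infinite order in $U(\bF_p)$.

\subsection{}
\label{def:bounded}
Given $\Phi\in U(\bF_p[t])$, put $P_0:=1$ and
$$ P_{j+1}:=\sigma^j(\Phi)\cdots\sigma(\Phi)\,\Phi
          =\sigma^j(\Phi)\,P_j=\sigma(P_j)\,\Phi .
$$
Let $\eps$ be a second variable, and define for $j\ge0$
$$ \Delta_j:=P_{j+1}(t+\eps)^{-1}\cdot
   \sigma^j\bigl(\Phi(t)-\Phi(t+\eps)\bigr)\cdot P_j(t)
   \quad\in R(\bF_p[t,\eps]).
$$
By an {\sl entry\/} of a series we mean a matrix entry of one of its
coefficients. All entries of $\Delta_j$ are divisible by $\eps^{q^j}$.

Let $\kappa>0$ be a real number. We say that $\Phi$ is
{\sl $\kappa$-bounded\/} if, for all $j\ge0$, every monomial $t^a\eps^b$
occurring in an entry of $\Delta_j$ satisfies $a\le\kappa b$.

\section{Lang torsors on the affine line}
\label{sect:torsors}

In this section we attach a tower to each admissible $\Phi$, and
establish all the properties we need except the genus bound.

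\subsection{}
\label{def:curves}
Let $\Phi=\sum\Phi_i\Pi^i$ be admissible. Let $Y_m$ be the
$\bF_p$-scheme of pairs $(t,u)\in\bA^1\times U_m$ such that
$$ \sigma(u)=\Phi(t)\,u .
$$
Writing $u=\sum x_i\Pi^i$ with $x_0=1$, this equation reads
$$ x_i^{(q)}-x_i=\sum_{h=1}^i\Phi_h(t)\,x_{i-h}^{(s^h)}
   \qquad(1\le i\le m).
$$
Thus $Y_m$ is obtained from $\bA^1$ by successively adjoining roots of
equations of the form $y^q-y=c$. It follows that $Y_m\to\bA^1$ and the
truncation maps $Y_{m+1}\to Y_m$ are finite and \'etale.

Let $Y_m^0$ be the connected component of $Y_m$ containing the
$\bF_p$-point $(0,1)$. It is geometrically connected, because it has a
rational point. Let $X_m$ be the smooth projective model of
$Y_m^0\otimes\bF_q$, and let $n_m$ be the degree of $t:X_m\to\bP^1$.

\begin{proposition}
\label{prop:torsor}
With the notation of~(\ref{def:curves}):
\begin{enumerate}
\item
the cover $X_m\to\bP^1$ is Galois, and its group $G_m$ is a $p$-group;
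\item
this cover is totally ramified over $\infty$;
\item
$N(X_m)\ge n_m+1$;
\item
$\gamma(X_m)=0$;
\item
$(X_m)$ is a tower.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $U_m(\bF_q)$ acts on $Y_m\otimes\bF_q$ by right multiplication
on $u$. If $(t,u)$ and $(t,u')$ are geometric points, then $u^{-1}u'$ is
fixed by $\sigma$. So $Y_m\otimes\bF_q$ is a $U_m(\bF_q)$-torsor over
$\bA^1$. Its component $Y_m^0\otimes\bF_q$ is a Galois cover, whose group
is the stabilizer of that component. This proves~(1).

For~(2), extend scalars to $\overline\bF_q$. Suppose that an inertia
group over $\infty$ is a proper subgroup of the $p$-group $G_m$. It then
lies in a normal subgroup of index $p$, which contains all the inertia
groups. The corresponding quotient of $X_m$ is a connected \'etale cover
of $\bP^1$ of degree $p$, and this is impossible.

By~(2), the unique point over $\infty$ is rational. The fibre of $Y_m$
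over $t=0$ is given by $\sigma(u)=u$, so it consists of $\bF_q$-points.
Exactly $n_m$ of them lie on $X_m$, whence~(3).

The Deuring--Shafarevich formula (see \cite{Crew}) states that for a
Galois cover $X\to X'$ of curves over $\overline\bF_q$ whose group $G$ is
a $p$-group,
$$ \gamma(X)-1=\#G\cdot(\gamma(X')-1)+\sum_{x\in X}(e_x-1),
$$
where $e_x$ is the ramification index. In our case it gives
$\gamma(X_m)-1=-n_m+(n_m-1)$, which is~(4).

Finally, let $(1,u)$ be a geometric point of $Y_m^0$ over $t=1$, and let
$f$ be its degree over $\bF_q$; then $f\le n_m$. As $\sigma$ fixes
$\Phi(1)$, we have $u=\sigma^f(u)=\Phi(1)^f u$. Hence $n_m$ is at least
the order of $\Phi(1)$ in $U_m(\bF_p)$, and this order tends to infinity
by admissibility. By~(3) we get $N(X_m)\to\infty$, and so
$g(X_m)\to\infty$ by the Weil bound.
\end{proof}

\section{Boundedness of ramification}
\label{sect:ramification}

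The purpose of this section is to prove:

\begin{theorem}
\label{thm:genus}
Suppose that $\Phi$ is admissible and $\kappa$-bounded. Then for every
$m\ge1$,
$$ 2g(X_m)-2\le\kappa\,n_m .
$$
\end{theorem}

\subsection{}
\label{def:taylor}
Fix $m$. Let $F$ be the function field of $X_m$, and let $u\in U_m(F)$ be
the tautological solution of $\sigma(u)=\Phi(t)u$. The field $F$ is
generated over $\bF_q$ by $t$ and the entries of $u$. Since $F$ is
separable over $\bF_q(t)$, there is a unique homomorphism of
$\bF_q$-algebras
$$ T:F\to F[[\eps]]\qquad\text{with}\qquad
   T(t)=t+\eps\quad\text{and}\quad T(f)\equiv f\bmod\eps
   \ \text{ for all $f$}.
$$
The coefficient of $\eps$ in $T(f)$ is $df/dt$.

\begin{lemma}
\label{lemma:taylor}
Put $W:=1+\sum_{j\ge0}\Delta_j\in U(\bF_p[t][[\eps]])$. Then
$$ T(u)=W\,u\qquad\text{in $U_m(F[[\eps]])$}.
$$
\end{lemma}

\begin{proof}
Put $W_j:=P_j(t+\eps)^{-1}P_j(t)$. The two expressions for $P_{j+1}$
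in~(\ref{def:bounded}) give respectively
$$ W_{j+1}-W_j=\Delta_j\qquad\text{and}\qquad
   W_{j+1}=\Phi(t+\eps)^{-1}\,\sigma(W_j)\,\Phi(t).
$$
By the first identity, $W_j$ converges $\eps$-adically to $W$, and
$W\equiv1\bmod\eps$. The second identity gives in the limit
$\sigma(W)\,\Phi(t)=\Phi(t+\eps)\,W$. Therefore
$$ \sigma(Wu)=\sigma(W)\,\Phi(t)\,u=\Phi(t+\eps)\,Wu .
$$
So $(t+\eps,Wu)$ and $(t+\eps,T(u))$ are $F[[\eps]]$-points of $Y_m$
over the same point of $\bA^1$, and they agree modulo $\eps$. They are
equal because $Y_m\to\bA^1$ is \'etale.
\end{proof}

\begin{proof}[Proof of~(\ref{thm:genus})]
Let $v$ be the normalized valuation of $F$ at its unique place over
$\infty$; thus $v(t)=-n_m$. Let $C$ be a complete algebraically closed
extension of the completion $F_v$, with absolute value $|\cdot|$. Choose
$\rho\in|C^\times|$ with
$$ \rho<|t|^{-\kappa};
$$
note that $\rho<1<|t|$. Consider the ring
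$$ \Acal:=\Bigl\{\ \sum_{b\ge0}c_b\eps^b\in C[[\eps]]\ :\
   |c_b|\,\rho^b\to0\ \Bigr\}.
$$
It is a Tate algebra in one variable. Hence it is a principal ideal
domain, and its Gauss norm $\|\sum c_b\eps^b\|:=\max|c_b|\rho^b$ is
multiplicative.

Since $\Phi$ is $\kappa$-bounded, each entry of $W$ has the form
$\sum w_b(t)\eps^b$ with $w_b\in\bF_p[t]$ of degree at most $\kappa b$.
We have
$$ |w_b(t)|\,\rho^b\le(|t|^\kappa\rho)^b\longrightarrow0,
$$
so the entries of $W$ lie in $\Acal$. Each entry of $Wu$ is a finite
$F$-linear combination of entries of $W$. By~(\ref{lemma:taylor}), $T$
therefore maps $t$ and the entries of $u$ into $\Acal$. It follows that
$T(F)$ lies in the fraction field of $\Acal$.

Choose $f\in F$ which is integral over $\bF_q[1/t]$ and satisfies
$v(f)=1$. The element $T(1/t)=(t+\eps)^{-1}$ lies in $\Acal$ and has norm
$|t|^{-1}<1$. So $T(f)$ is a root of a monic polynomial whose
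coefficients lie in $\Acal$ and have norm at most~$1$. As $\Acal$ is
integrally closed, we get $T(f)\in\Acal$. As the norm is multiplicative,
we get $\|T(f)\|\le1$. The coefficient of $\eps$ in $T(f)$ thus satisfies
$$ |df/dt|\cdot\rho\le1 .
$$
Letting $\rho$ tend to $|t|^{-\kappa}$, we obtain $|df/dt|\le|t|^\kappa$.
Since $f$ is a uniformizer, this means that
$$ v(dt)=-v(df/dt)\le\kappa\,n_m .
$$
The differential $dt$ has no other zeros or poles on $X_m$, because the
cover is \'etale over $\bA^1$. The place $v$ has degree one. Hence
$2g(X_m)-2=v(dt)$, and the theorem follows.
\end{proof}

Combining~(\ref{thm:genus}) with~(\ref{prop:torsor}), we obtain:

\begin{corollary}
\label{cor:tower}
Suppose that $\Phi$ is admissible and $\kappa$-bounded. Then $(X_m)$ is a
tower of Galois $p$-covers of $\bP^1$, of $p$-rank zero, with
$$ N(X_m)>\frac2\kappa\,\bigl(g(X_m)-1\bigr)\qquad\text{for all $m$}.
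$$
\end{corollary}

\section{Towers of $p$-rank zero}
\label{sect:towers}

It remains to exhibit suitable elements $\Phi$.

\begin{lemma}
\label{lemma:scalar}
Let $d=1$ and $1<s<q$. Then $\Phi=1+t\Pi$ is admissible, and it is
$\kappa$-bounded for
$$ \kappa=\frac1{s-1}+\frac1{q/s-1}.
$$
\end{lemma}

\begin{proof}
The ring $R(\bF_p)$ is the ordinary power series ring $\bF_p[[\Pi]]$, in
which $1+\Pi$ has infinite order. So $\Phi$ is admissible.

Fix $j\ge0$ and write $t'=t+\eps$. We expand the three factors of
$\Delta_j$. The first is
$$ P_{j+1}(t')^{-1}
   =(1+t'\Pi)^{-1}(1+t'^{\,q}\Pi)^{-1}\cdots(1+t'^{\,q^j}\Pi)^{-1}.
$$
The second is $-\eps^{q^j}\Pi$. The third is
$$ P_j(t)=(1+t^{q^{j-1}}\Pi)\cdots(1+t^q\Pi)(1+t\Pi).
$$
Hence $\Delta_j$ is a signed sum of words
$$ (t'^{\,q^{i_1}}\Pi)\cdots(t'^{\,q^{i_L}}\Pi)\cdot(\eps^{q^j}\Pi)\cdot
   (t^{q^{k_1}}\Pi)\cdots(t^{q^{k_M}}\Pi),
$$
with finitely many in each degree in $\Pi$. Here $L,M\ge0$, each
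$i_h\le j$, and $j>k_1>\dots>k_M\ge0$. In particular $k_h\le j-h$.

Moving all the $\Pi$'s to the right turns such a word into
$t'^{\,a'}\,\eps^{\,b}\,t^{\,a''}\,\Pi^{L+M+1}$, where $b=q^js^L$ and
\begin{align*}
 a'&=\sum_{h=1}^Lq^{i_h}s^{h-1}
    \le q^j\,\frac{s^L-1}{s-1}\le\frac b{s-1},\\
 a''&=\sum_{h=1}^Mq^{k_h}s^{L+h}
    \le b\sum_{h\ge1}\Bigl(\frac sq\Bigr)^h=\frac b{q/s-1}.
\end{align*}
Each monomial of $(t+\eps)^{a'}\eps^b\,t^{a''}$ therefore has degree at
most $\kappa b$ in $t$, and degree at least $b$ in $\eps$.
\end{proof}

\subsection{\it Proof of~(\ref{thm:main})}
For $\Phi=1+t\Pi$, the equations in~(\ref{def:curves}) are those of the
theorem, and the point $(0,1)$ is the origin. Assertions (i)--(iii)
follow from~(\ref{lemma:scalar}) and~(\ref{cor:tower}). If $q=s^2$, then
$2/\kappa=\sqrt q-1$, and the Drinfeld--Vl\u{a}du\c{t} bound forces
$\lambda(\Xbold)=A(q)=\sqrt q-1$.
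\qed

\begin{remark}
The curve $X_1$ is the projective line with coordinate $x_1$. If $q=s^2$,
then $X_2$ is the Hermitian curve $x_2^s+x_2=x_1^{s+1}$. If $p=2$ and
$q=2s^2$, then $X_2$ is the Suzuki curve $x_2^q-x_2=x_1^s(x_1^q-x_1)$.
Both of these classical curves of $p$-rank zero thus begin a good tower
in which the $p$-rank remains zero.
\end{remark}

\subsection{\it Proof of~(\ref{thm:prime})}
Take $q=p$, $d=2$ and $s=1$, so that $\Pi$ is a central variable. Put
$$ \Phi:=\begin{pmatrix}1&t\Pi\\0&1\end{pmatrix}
         \begin{pmatrix}1&0\\t\Pi&1\end{pmatrix}
        =\begin{pmatrix}1+t^2\Pi^2&t\Pi\\t\Pi&1\end{pmatrix}.
$$
An element of finite order in the pro-$p$ group $U(\bF_p)$ is a unipotent
matrix, and so has trace~$2$. The trace of $\Phi(1)$ is $2+\Pi^2$. Hence
$\Phi$ is admissible.

Both $\Phi$ and $\Phi^{-1}$ have degree~$2$ in $t$, while
$\Phi(t)-\Phi(t+\eps)$ has degree at most~$1$ in $t$. The degree of
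$\Delta_j$ in $t$ is therefore at most
$$ 2\,\frac{p^{j+1}-1}{p-1}+p^j+2\,\frac{p^j-1}{p-1}
   \ \le\ \frac{3p+1}{p-1}\;p^j .
$$
Since $\Delta_j$ is divisible by $\eps^{p^j}$, we see that $\Phi$ is
$\kappa$-bounded for $\kappa=(3p+1)/(p-1)$. Now apply~(\ref{cor:tower}).
\qed

\subsection{\it Proof of~(\ref{cor:bilinear})}
We use the interpolation method of \cite{CC}, in the manner of \cite{STV}
and \cite{CCX}. Let $X=X_m$ be a curve of the optimal tower
in~(\ref{thm:main}), with $m$ large. Write $g$, $N$ and $h$ for its
genus, its number of rational points and its class number. The number
$h$ is odd.

Put $n:=\lfloor(N-g+1)/2\rfloor$. Since $N>3(g-1)$, we have $n\ge g-1$.
By the Weil bound, $X$ then has a closed point $Q$ of degree $n$. Let $S$
be a sum of $2n+g-1\le N$ distinct rational points. The two maps
$$ \Pic^{n+g-1}(X)\to\Pic^{g-1}(X),\qquad
   D\mapsto D-Q\quad\text{and}\quad D\mapsto2D-S,
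$$
are bijective; for the second, this is because $h$ is odd. By an
inequality of Niederreiter and Xing \cite{NX}, the number of effective
divisors of degree $g-1$ on $X$ is at most $h/(\sqrt q-1)^2$, which is
less than $h/2$. So we can choose $D$ such that neither $D-Q$ nor $2D-S$
is equivalent to an effective divisor.

For this $D$, the Riemann--Roch theorem gives
$H^0(X,\Ocal(D-Q))=H^1(X,\Ocal(D-Q))=0$. After trivializing $\Ocal(D)$ at
$Q$ and at the points of $S$, we obtain by restriction
$$ H^0(X,\Ocal(D))\xrightarrow{\ \cong\ }\bF_{q^n}
   \qquad\text{and}\qquad
   H^0(X,\Ocal(2D))\hookrightarrow\bF_q^{\,2n+g-1}.
$$
Given $x,y\in\bF_{q^n}$, lift them to sections of $\Ocal(D)$. The product
of the lifts is a linear function of its values on $S$, and its value at
$Q$ is $xy$. Hence $\mu_q^{\rm sym}(n)\le2n+g-1$. As $m\to\infty$ we have
$n/g\to(\sqrt q-2)/2$, and the corollary follows.
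\qed

\end{document}
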